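# The Weyl constant for the $p$-widths of Finsler surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the $p$-widths of a compact surface with a continuous reversible Finsler metric satisfy $\omega_p\sim\sqrt{\pi p\,\mathrm{Area}_{HT}}$, where $\mathrm{Area}_{HT}$ is the Holmes–Thompson area. This determines the constant of the anisotropic Weyl law in dimension two. The proof rests on an exact formula for all the $p$-widths of a flat torus with an arbitrary norm. We also find all the $p$-widths of a square whose norm is symmetric about the axes.

## 1. Introduction

Let $M$ be a compact Riemannian surface, possibly with boundary. Its $p$-widths $\omega_1\le\omega_2\le\cdots$, studied by Gromov [7] and Guth [8], are min-max values of length on the space of mod 2 cycles. Liokumovich, Marques and Neves [11] proved the Weyl law
$$\lim_{p\to\infty}\omega_p\,p^{-1/2}=a(1)\sqrt{\mathrm{Area}(M)},$$
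and Chodosh and Mantoulidis [3] obtained $a(1)=\sqrt\pi$ by computing the widths of the round sphere. Low widths are known for ellipsoids (Aiex [1]), the disk (Donato [6]) and some polygons (Chodosh and Cholsaipant [2]). All widths are known for the projective plane and the hemisphere (Marx-Kuo [14, 15]). Recently Sun [20] found a lattice-polygon formula for Euclidean flat tori and their finite quotients.

The widths still make sense when length is measured by a Finsler metric. De Rosa and Halavati [5] proved a Weyl law for anisotropic integrands, in which the universal constant is replaced by a function of the integrand frozen at a point. To our knowledge, the value of this function has not been found for any non-Euclidean norm on the plane. The argument of [3] depends on the integrability of the sine-Gordon equation, through the work of Liu and Wei [12], and we know of no anisotropic substitute.

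Here we determine this function for every planar norm (Theorem 4.5): *for each continuous reversible Finsler metric $F$ on a compact surface,*
$$\lim_{p\to\infty}\frac{\omega_p(M,F)}{\sqrt p}=\sqrt{\pi\,\mathrm{Area}_{HT}(M,F)}.$$
The main step is an exact computation (Theorem 4.3): *for each norm $F$, the $p$-width of $\mathbb R^2/\mathbb Z^2$ is half the least $F$-perimeter of an origin-symmetric convex lattice polygon containing at least $p+1$ lattice points.* Theorem 4.4 is a free boundary version. For example, it gives $\omega_p=\lceil2\sqrt{p+1}\,\rceil-2$ for the unit square with the $\ell^1$ norm. The Euclidean cases of Theorems 4.3 and 4.4 are due to Sun, and the Riemannian case of Theorem 4.5 is due to [3, 11]. Our proofs do not use the results of [3, 5, 11, 20].

As in the work of Donato [6] for the disk, after Aiex [1], upper bounds come from algebraic sweepouts, measured by counting intersections with lines. For lower bounds, an integrality property confines the min-max objects to a discrete list, and Lusternik–Schnirelmann theory locates the widths in that list. In [6] an analogous list consists of geodesic networks and comes from a regularity theorem. We need an argument that works for nonsmooth norms. We discretize a sweepout into two-colourings with a few small blank spots, and attach a lattice polygon to each colouring. Each vertex of this polygon carries a canonical height function, and hence a phase. The phases define an odd map to a complex whose dimension is a count of lattice points.

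Several ingredients have predecessors. The polygon is the dual unit ball of an intersection norm, and the integrality of such balls is known from Schrijver [19] and Cossarini and Dehornoy [4]. Height functions and their polygons of slopes come from tilings and dimers [21, 10]. The discretization is a version of Almgren–Pitts interpolation [16]. Hutchings [9] found a similar lattice-polygon formula for the ECH capacities of cotangent disk bundles of normed tori.

Section 2 fixes notation. Section 3 constructs the polygons and the odd map. Section 4 computes the widths and proves the Weyl law. The discretization is carried out in Section 5 (Appendix).

## 2. Preliminaries

### 2.1. Sweepouts and widths

A *Finsler metric* on a compact connected smooth surface $M$ is a continuous function $F$ on $TM$ that is a norm on each tangent plane. We assume neither smoothness nor strict convexity. Let $B_x$ be the unit ball at $x$ and $B_x^\circ$ its polar. The Holmes–Thompson area, computed in any charts, is
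$$\mathrm{Area}_{HT}(M,F)=\frac1\pi\int_M|B_x^\circ|\,dx.$$
For a set $\Omega\subset M$ of finite perimeter put
$$\mathbf M_F(\Omega)=\int_{\partial^*\Omega\cap\,\mathrm{int}(M)}F(\tau)\,d\mathcal H^1.$$
Here the unit tangent $\tau$ and the measure $\mathcal H^1$ refer to any auxiliary Riemannian metric.

A *$\mathbb Z_2$-complex* is a finite simplicial complex $X$ with a free simplicial involution $x\mapsto-x$. Let $w\in H^1(X/\pm;\mathbb Z_2)$ be the class of the double cover. Equivariant maps are called *odd*, and they pull $w$ back to $w$.

**Definition 2.1.** A *$p$-sweepout* is an $L^1$-continuous family $(\Omega_x)_{x\in X}$ of sets of finite perimeter, where $X$ is a $\mathbb Z_2$-complex with $w^p\ne0$ and $\Omega_{-x}=M\setminus\Omega_x$. It has *no concentration of mass* if the length of $\partial^*\Omega_x$ in balls of radius $r$ tends to zero uniformly as $r\to0$. The *$p$-width* $\omega_p(M,F)$ is the infimum of $\sup_x\mathbf M_F(\Omega_x)$ over all $p$-sweepouts with no concentration of mass.

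This is the usual definition, lifted to the double cover of the space of relative mod 2 boundaries (see [13, Section 5] and [2, Section 2]). Our lower bounds do not use the no-concentration condition.

We use the Lusternik–Schnirelmann principle in the following form. If $X$ is a union of invariant subcomplexes $X_i$, and $w^{p_i}=0$ on $X_i/\pm$ for each $i$, then $w^{\sum p_i}=0$ on $X/\pm$.

### 2.2. Normed tori

Let $T=\mathbb R^2/\mathbb Z^2$ and $Q=[0,1]^2$. Since the norm is arbitrary, $T$ represents every flat torus after a linear change of coordinates. Write $\alpha\wedge v=\det(\alpha,v)$.

Convex polygons are allowed to be segments or points, and the perimeter of a segment is twice its length. A compact convex set $K$ is *symmetric* if $K=-K$. For such a set put
$$N(K)=\#(K\cap\mathbb Z^2),\qquad h_K(\alpha)=\max_{v\in K}\alpha\wedge v.$$
For $q\ge0$ define
$$\ell_q(F)=\min\left\{\tfrac12\mathrm{Per}_F(P):\ P\text{ a symmetric convex lattice polygon},\ N(P)\ge q+1\right\}.$$

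For primitive $\alpha\in\mathbb Z^2$, the fibres $\Lambda_{\alpha,t}=\{z:\alpha\wedge z=t\}$, $t\in\mathbb R/\mathbb Z$, are closed lines in $T$ of class $\alpha$. The area formula gives, for a rectifiable set $\Gamma\subset T$,
$$\int_0^1\#(\Gamma\cap\Lambda_{\alpha,t})\,dt=\int_\Gamma|\alpha\wedge\tau|\,d\mathcal H^1.\tag{2.1}$$

Call a norm *rational* if it is a finite sum $\sum c_j|\alpha_j\wedge\cdot\,|$ with $c_j>0$ and primitive $\alpha_j\in\mathbb Z^2$. Since $\int_{\partial K}|\alpha\wedge\tau|=4h_K(\alpha)$, a rational norm satisfies
$$\tfrac12\mathrm{Per}_F(K)=2\sum_jc_jh_K(\alpha_j).\tag{2.2}$$
For every norm $F$ and every $\kappa>0$ there is a rational norm $F'$ with $F\le F'\le(1+\kappa)F$. Indeed, $F$ is the support function of $B^\circ$. This body can be approximated by symmetric polygons with rational vertices, and these are Minkowski sums of rational segments.

**Lemma 2.2.** *Let $A=|B^\circ|$, and let $W$ be $B^\circ$ rotated by a right angle. There is $C=C(F)$ such that, for every $q\ge0$:*

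(i) *$\ell_q(F)\ge\sqrt{Aq}-C$;*

(ii) *some $t>0$ satisfies $N(tW)\ge q+1$ and $\frac12\mathrm{Per}_F(tW)\le\sqrt{Aq}+C$.*

*Proof.* Half the $F$-perimeter of $K$ is the mixed area $V(K,W)$. Thus $\frac12\mathrm{Per}_F(tW)=At$, and $N(tW)=At^2+O(t+1)$ gives (ii).

Let $P$ be a convex lattice polygon with $\ell=\frac12\mathrm{Per}_F(P)$. Minkowski's inequality $V(P,W)^2\ge|P||W|$ gives $|P|\le\ell^2/A$. By Pick's formula, $N(P)-1\le\ell^2/A+O(\ell)$. This gives (i). ∎

## 3. Partial Colourings

### 3.1. Discrete families

Let $S$ be either $Q$ or a finite disjoint union of copies of $T$. Each component carries a norm, and $\mathbf M$ denotes total length.

A *partial colouring* is a function $u:S\to\{-1,0,1\}$ that is constant on the triangles of some triangulation by straight triangles. Functions that agree almost everywhere are identified. The set $\{u=0\}$ is the *blank zone*.

Write $u\preceq u'$ if $u'=u$ wherever $u'\neq0$, so that $u'$ is obtained from $u$ by erasing. A *completion* of $u$ is a partial colouring $\bar u\preceq u$ with empty blank zone. Its length is $\mathbf M(\bar u)=\mathbf M(\{\bar u=1\})$.

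For a finite set $\mathcal U$ of partial colourings, $|\mathcal U|$ denotes the simplicial complex whose simplices are the chains in $\mathcal U$. If $\mathcal U=-\mathcal U$ and $0\notin\mathcal U$, it is a $\mathbb Z_2$-complex.

**Proposition 3.1.** *Let $X$ be a $\mathbb Z_2$-complex of dimension $d\ge1$. Let $(\Omega_x)_{x\in X}$ be an $L^1$-continuous family in $S$ with $\Omega_{-x}=S\setminus\Omega_x$ and $\mathbf M(\Omega_x)\le L$. Let $\varepsilon>0$, and let $\delta$ satisfy $1/\delta\in\mathbb N$ and $d\delta^2<1$. Then there are a finite set $\mathcal U=-\mathcal U$ of partial colourings and an odd continuous map $X\to|\mathcal U|$ such that, for each $u\in\mathcal U$:*

(i) *the blank zone of $u$ is covered by $d$ axis-parallel squares of side $\delta$;*

(ii) *$u$ has a completion of length at most $L+\varepsilon$.*

The proof is in the Appendix.

### 3.2. The polygon of a partial colouring

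For the rest of this section, fix a finite set $\mathcal U=-\mathcal U$ of partial colourings of $T$. Fix also a triangulation by small straight triangles on which all members of $\mathcal U$ are constant.

Draw the dual graph $G$ in $T$, with vertices at the barycentres and edges through the midpoints of the sides. This graph is embedded. For $u\in\mathcal U$, let $G_u$ be the subgraph induced by the triangles that are not blank. For a walk $\gamma$ in $G_u$, let $\nu_u(\gamma)$ be the number of steps at which the colour changes. A closed walk has a homology class $[\gamma]\in\mathbb Z^2$. Define
$$P_u=\left\{v\in\mathbb R^2:\ 2[\gamma]\wedge v\le\nu_u(\gamma)\text{ for every closed walk }\gamma\text{ in }G_u\right\}.$$

Closed walks split into cycles, so finitely many of these inequalities suffice. Reversing walks shows that $P_u$ is symmetric, and it contains $0$. Directly from the definition,
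$$P_{-u}=P_u,\qquad u\preceq u'\ \Longrightarrow\ P_u\subset P_{u'}.\tag{3.1}$$

For example, take the checkerboard bounded by the two closed diagonals of $T$, and erase small neighbourhoods of the two crossings. Then $P_u=\{|v_1|+|v_2|\le1\}$.

**Lemma 3.2.** *Given a norm $F$, an integer $m$ and $\varepsilon>0$, the following holds for all sufficiently small $\delta$, independently of $\mathcal U$ and of the triangulation. If the blank zone of $u$ is covered by $m$ axis-parallel squares of side $\delta$, then $P_u$ is bounded, and every completion $\bar u$ satisfies*
$$\tfrac12\mathrm{Per}_F(P_u)\le(1+\varepsilon)\,\mathbf M_F(\bar u).$$

*Proof.* Choose $\kappa\in(0,1)$ with $(1+\kappa)/(1-\kappa)\le1+\varepsilon$. Choose a rational norm $F'=\sum c_j|\alpha_j\wedge\cdot\,|$ with $F\le F'\le(1+\kappa)F$. Suppose that $m\delta\|\alpha_j\|_1\le\kappa$ for every $j$.

Let $\Gamma$ be the boundary of $\{\bar u=1\}$. The lines $\Lambda_{\alpha_j,t}$ that meet one of the squares correspond to a set of $t$ of measure at most $\kappa$. By (2.1), some line $\Lambda_{\alpha_j,t}$ misses the squares and the vertices of the triangulation, and meets $\Gamma$ at most
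$$(1-\kappa)^{-1}\int_\Gamma|\alpha_j\wedge\tau|\,d\mathcal H^1$$
times. The triangles that it crosses form a closed walk in $G_u$ of class $\alpha_j$. Hence $2h_{P_u}(\alpha_j)$ is at most the displayed quantity. The $\alpha_j$ span the plane, so $P_u$ is bounded. Multiply by $c_j$, sum over $j$, and use (2.2). ∎

### 3.3. Height functions

Suppose that $P_u$ is bounded, and let $v$ be one of its vertices. If $P_u=\{0\}$, this means $v=0$. Call a closed walk $\gamma$ in $G_u$ *tight* if
$$[\gamma]\ne0\quad\text{and}\quad 2[\gamma]\wedge v=\nu_u(\gamma).$$
Let $\mathcal F(u,v)$ be the union of the tight walks, and let $\widetilde{\mathcal F}(u,v)$ be its preimage in $\mathbb R^2$.

A *height function* for $(u,v)$ is an integer-valued function $H$ on the vertices of $\widetilde{\mathcal F}(u,v)$ such that:

(a) $(-1)^H=u$;

(b) $H(b)-H(a)=\nu_u(ab)$ for every step $ab$ of a lift of a tight walk.

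**Lemma 3.3.** *The graph $\widetilde{\mathcal F}(u,v)$ is connected, and $v\in\mathbb Z^2$. A height function exists and is unique up to an even constant. It satisfies*
$$H(a+\lambda)=H(a)+2\lambda\wedge v\qquad(\lambda\in\mathbb Z^2).\tag{3.2}$$

*Proof.* Since $v$ is a vertex, there are tight walks $\gamma_1,\gamma_2$ with linearly independent classes. A closed walk of nonzero class lifts to bi-infinite paths, each at bounded distance from a line in the direction of that class. Two such paths with nonparallel directions must meet. Because $G$ is embedded, they then share a vertex.

Thus every lift of $\gamma_1$ meets every lift of $\gamma_2$. Every lift of any other tight walk meets the lifts of $\gamma_1$ or of $\gamma_2$. This proves connectedness, and uniqueness follows.

Give each directed edge $ab$ of $G_u$ the cost
$$c(ab)=\nu_u(ab)-2(\tilde b-\tilde a)\wedge v,$$
where $\tilde a\tilde b$ is any lift. Since $v\in P_u$, closed walks have nonnegative cost. Hence the least cost $\phi(a)$ of a walk ending at $a$ is finite, and
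$$\phi(b)-\phi(a)\le c(ab).$$
A tight walk has cost zero, so equality holds at each of its steps. Therefore
$$H(\tilde a)=\phi(a)+2\tilde a\wedge v+\mathrm{const}$$
satisfies (b) and (3.2).

Choose the constant so that $H$ is an integer of the correct parity at one vertex of $\widetilde{\mathcal F}(u,v)$. By (b) and connectedness, the same holds at all of its vertices.

Finally, $\tilde a$ and $\tilde a+\lambda$ have the same colour. By (3.2), $\lambda\wedge v$ is an integer for every $\lambda\in\mathbb Z^2$. So $v\in\mathbb Z^2$. ∎

In particular, every bounded $P_u$ is a lattice polygon. By (3.2), the function
$$a\longmapsto\tfrac12H(a)-a\wedge v$$
descends to the finite vertex set of $\mathcal F(u,v)$. Denote its mean value by $\theta(u,v,H)$. Adding an integer $k$ to $H$ adds $k/2$ to this mean.

We also need a restriction property. Suppose that $u\preceq u'$ and that $v$ is a vertex of both $P_u$ and $P_{u'}$. A tight walk for $u'$ is then a tight walk for $u$. Hence
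$$\text{a height function for }(u,v)\text{ restricts to a height function for }(u',v).\tag{3.3}$$

### 3.4. An odd map

Call $\mathcal U$ *reflection-invariant* if each of its members, and the chosen triangulation, is invariant under both coordinate reflections of $T$. In that case each $P_u$ is symmetric about both axes. Let $N_+(P)$ be the number of lattice points of $P$ in the closed first quadrant.

**Proposition 3.4.** *Suppose that every $P_u$, $u\in\mathcal U$, is bounded.*

(i) *If $N(P_u)\le q$ for all $u$, then $w^q=0$ on $|\mathcal U|/\pm$.*

(ii) *If $\mathcal U$ is reflection-invariant and $N_+(P_u)\le q$ for all $u$, then $w^q=0$ on $|\mathcal U|/\pm$.*

*Proof.* (i) Order $\mathbb R^2$ lexicographically, and let $v(u)$ be the largest point of $P_u$. It is a vertex, hence a lattice point, and $v(u)\ge0$.

Consider a point $y=\sum t_ju_j$ in the simplex of a chain $u_0\prec\cdots\prec u_m$. For a lattice point $v\ge0$ put
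$$J_v=\{j:v(u_j)=v\},\qquad s_v=\sum_{j\in J_v}t_j.$$
If $s_v=0$, set $c_v(y)=0$. Otherwise choose a height function $H$ for $(u_{\min J_v},v)$. By (3.3) it restricts to a height function for each $(u_j,v)$ with $j\in J_v$. Set
$$c_v(y)=s_v\exp\Big(\frac{2\pi i}{s_v}\sum_{j\in J_v}t_j\,\theta(u_j,v,H)\Big).$$

Adding an even integer to $H$ does not change $c_v(y)$. By Lemma 3.3 and (3.3), the definition is therefore independent of $H$ and compatible with passing to faces. It is continuous, including where $s_v=0$, because $|c_v|=s_v$. The map $c=(c_v)_{v\ge0}$ has four properties.

1. We have $\sum_v|c_v(y)|=1$.
2. It is odd. Replacing each $u_j$ by $-u_j$ preserves the polygons and the tight walks, and replaces $H$ by $H+1$.
3. The coordinate $c_0$ is real. For $v=0$, tight walks have no colour changes, so $H$ is a constant integer.
4. By (3.1), $c_v(y)\ne0$ implies $v\in P_{u_m}$.

For a symmetric polygon $P$, consider the families $(c_v)_{v\ge0}$ supported in $P$, with $c_0\in\mathbb R$ and all other $c_v\in\mathbb C$. They form a real vector space of dimension $N(P)$. Hence $c$ maps $|\mathcal U|$ into a finite union of coordinate spheres of dimension at most $q-1$.

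This union is a subcomplex of a join of $S^0$ and circles. It is thus a $\mathbb Z_2$-complex of dimension at most $q-1$, on whose quotient $w^q=0$. Pulling back by $c$ proves (i).

(ii) Now $v(u)$ lies in the closed first quadrant. It suffices to prove that every $c_v$ is real, since the spheres above then have dimension at most $N_+(P_u)-1$.

Applying $z\mapsto-z$ to a tight walk and then reversing it gives another tight walk. So $\widetilde{\mathcal F}(u,v)$ is centrally symmetric, and $a\mapsto-H(-a)$ is again a height function. By uniqueness,
$$H(a)+H(-a)=2k$$
for an integer $k$ independent of $a$. The same $k$ works for every restriction of $H$. Averaging over the centrally symmetric set $\mathcal F(u_j,v)$ gives $\theta(u_j,v,H)=k/2$ for all $j\in J_v$. Thus $c_v=\pm s_v$. ∎

## 4. The Widths of Finsler Surfaces

### 4.1. A sweepout for $T$

For a symmetric compact convex set $K$, let $V_K$ be the space of real trigonometric polynomials
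$$f(z)=\sum_{v\in K\cap\mathbb Z^2}a_v\,e^{2\pi i\,z\wedge v},\qquad a_{-v}=\overline{a_v}.$$
Its real dimension is $N(K)$.

**Lemma 4.1.** *The sets $\{f>0\}$, with $f$ in the unit sphere of $V_K$, form an $(N(K)-1)$-sweepout with no concentration of mass. For every norm $F$,*
$$\mathbf M_F(\{f>0\})\le\tfrac12\mathrm{Per}_F(K).$$

*Proof.* A nonzero $f$ vanishes on a null set, so the family is $L^1$-continuous and odd.

Fix a primitive $\alpha$. For almost every $t$, the restriction of $f$ to $\Lambda_{\alpha,t}$ is a nonzero trigonometric polynomial of degree at most $h_K(\alpha)$. It has at most $2h_K(\alpha)$ zeros. By (2.1) and (2.2), the inequality holds for rational norms. By approximation it holds for all norms.

The same count for horizontal and vertical lines bounds the length of the zero set in a square of side $r$ by $C(K)r$. This excludes concentration of mass. ∎

### 4.2. The widths of $T$ and $Q$

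We prove the lower bound for several tori at once, as this is the form needed for the Weyl law.

**Proposition 4.2.** *Let $S=T_1\sqcup\cdots\sqcup T_k$ be a union of copies of $T$ with norms $F_1,\dots,F_k$. Let $p\ge1$, and let $p_i\ge0$ be integers with $\sum p_i\le p$. Then every $p$-sweepout of $S$ satisfies*
$$\sup_x\mathbf M(\Omega_x)\ge\sum_i\ell_{p_i}(F_i).$$

*Proof.* Suppose that the supremum $L$ is finite, and let $\varepsilon>0$. Apply Proposition 3.1 with $\delta$ so small that Lemma 3.2 holds for each $F_i$ with $m=\dim X$. We obtain $\mathcal U$ with $w^p\ne0$ on $|\mathcal U|/\pm$.

Let $P_u^i$ be the polygon of $u|_{T_i}$, and put
$$\mathcal U_i=\{u\in\mathcal U:N(P_u^i)\le p_i\}.$$
Restriction to $T_i$ is odd and preserves the order. So Proposition 3.4(i) gives $w^{p_i}=0$ on $|\mathcal U_i|/\pm$.

By (3.1), a chain lies in $\mathcal U_i$ as soon as its largest element does. If the sets $\mathcal U_i$ covered $\mathcal U$, the subcomplexes $|\mathcal U_i|$ would therefore cover $|\mathcal U|$. The Lusternik–Schnirelmann principle would then give $w^p=0$, a contradiction.

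Hence some $u$ has $N(P_u^i)\ge p_i+1$ for every $i$. By Lemma 3.3 these are lattice polygons. Lemma 3.2 gives
$$\sum_i\ell_{p_i}(F_i)\le\sum_i\tfrac12\mathrm{Per}_{F_i}(P_u^i)\le(1+\varepsilon)(L+\varepsilon).$$
Let $\varepsilon\to0$. ∎

**Theorem 4.3.** *For every norm $F$ on $\mathbb R^2$ and every $p\ge1$,*
$$\omega_p(T,F)=\ell_p(F).$$

*Proof.* Lemma 4.1, applied to a minimizing polygon, gives the upper bound. Proposition 4.2 with $k=1$ gives the lower bound. ∎

The sides of a symmetric lattice polygon are pairs of opposite lattice vectors. So each of these widths is the total length of a finite collection of closed geodesics.

**Theorem 4.4.** *Let $F$ be a norm invariant under both coordinate reflections. Then*
$$\omega_p(Q,F)=\min\tfrac14\mathrm{Per}_F(P),$$
*where the minimum is over convex lattice polygons $P$ that are symmetric about both axes and satisfy $N_+(P)\ge p+1$. For the $\ell^1$ norm,*
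$$\omega_p(Q,\ell^1)=\lceil2\sqrt{p+1}\,\rceil-2.$$

*Proof.* Unfold a function $u$ on $Q$ to the function
$$\hat u(z_1,z_2)=u(2|z_1|,2|z_2|),\qquad |z_1|,|z_2|\le\tfrac12,$$
on $T$. Unfolding doubles the length of a colouring.

For the upper bound, take the span of the functions $\cos(\pi v_2z_1)\cos(\pi v_1z_2)$, where $v$ runs over the lattice points of $P$ in the closed first quadrant. This space has dimension $N_+(P)$, and it unfolds into $V_P$. Apply Lemma 4.1.

For the lower bound, apply Proposition 3.1 to a $p$-sweepout of $Q$ with lengths at most $L$. Unfold the resulting colourings, together with a triangulation adapted to them. This gives a reflection-invariant family whose blank zones are covered by $4\dim X$ small squares. By Proposition 3.4(ii), some member has $N_+(P_{\hat u})\ge p+1$. For small $\delta$, Lemma 3.2 gives
$$\tfrac12\mathrm{Per}_F(P_{\hat u})\le2(1+\varepsilon)(L+\varepsilon).$$
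Letting $\varepsilon\to0$ proves the formula.

For the $\ell^1$ norm, replacing $P$ by its bounding rectangle $[-a,a]\times[-b,b]$ preserves the perimeter and does not decrease $N_+$. The width is therefore the least value of $a+b$ with $(a+1)(b+1)\ge p+1$. This equals $\lceil2\sqrt{p+1}\,\rceil-2$. ∎

### 4.3. The Weyl law

**Theorem 4.5.** *Let $M$ be a compact connected surface, possibly with boundary, and let $F$ be a continuous reversible Finsler metric on $M$. Then*
$$\lim_{p\to\infty}\frac{\omega_p(M,F)}{\sqrt p}=\sqrt{\pi\,\mathrm{Area}_{HT}(M,F)}.$$

*Proof.* Fix a smooth triangulation of $M$, and parametrize each face by the triangle $\{z_1,z_2\ge0,\ z_1+z_2\le1\}$. The grid of mesh $1/n$ cuts this triangle into full squares and $n$ half-squares. Call the resulting cells $R_i$. Rescale each cell onto $Q$ or onto half of $Q$. Let $F_i$ be the norm obtained in these coordinates by freezing $F$ at a point of $R_i$, and let $A_i$ be the area of its polar unit ball.

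Given $\varepsilon>0$, uniform continuity allows us to fix $n$ so that:

- on each cell, $F$ and $F_i$ agree up to a factor $1+\varepsilon$;
- the sum of the $A_i$ over the full cells, and the sum over all cells, are both within $\varepsilon$ of $\pi\,\mathrm{Area}_{HT}(M,F)$.

The second condition holds because both sums are Riemann sums for $\int_M|B_x^\circ|\,dx$, and the half-squares contribute $O(1/n)$. Below, $C$ denotes constants that may depend on $n$ but not on $p$.

*Lower bound.* Take a $p$-sweepout of $M$ with lengths at most $L$, and restrict it to the full cells. Identify opposite sides of each cell to obtain a torus $T_i$. This adds length only along the identified sides. We obtain a $p$-sweepout of $\bigsqcup T_i$ with lengths at most $(1+\varepsilon)L+C$.

Let $A$ be the sum of the $A_i$ over the full cells, and put $p_i=\lfloor pA_i/A\rfloor$. Proposition 4.2 and Lemma 2.2(i) give
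$$(1+\varepsilon)L+C\ge\sum_i\sqrt{A_ip_i}-C\ge\sqrt{Ap}-C.$$

*Upper bound.* We now use all the cells. For each $i$, order the real trigonometric basis on $T$ by the gauge of the body $W$ associated with $F_i$ in Lemma 2.2. Let $S_i^q$ be the unit sphere in the span of the first $q+1$ basis functions. These spheres are nested. By Lemmas 2.2(ii) and 4.1,
$$\mathbf M_{F_i}(\{f>0\})\le\sqrt{A_iq}+C\qquad(f\in S_i^q).$$

Give each $S_i^p$ the cell structure whose $q$-skeleton is $S_i^q$, with two cells in each dimension. The $p$-skeleton of $\prod_iS_i^p$ is
$$Y=\bigcup_{\sum q_i\le p}\ \prod_iS_i^{q_i}.$$
The product is $(p-1)$-connected, so $Y$ is too. Extending over successive hemispheres gives an odd map $S^p\to Y$, where the involution on $Y$ negates all factors.

To $(f_i)\in Y$ assign the subset of $M$ that agrees with $\{f_i>0\}$ on $R_i$. Composing with the odd map gives a $p$-sweepout with no concentration of mass. The cell boundaries contribute a bounded length. By the Cauchy–Schwarz inequality,
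$$\omega_p(M,F)\le(1+\varepsilon)\max_{\sum q_i\le p}\sum_i\sqrt{A_iq_i}+C\le(1+\varepsilon)\Big(p\sum_iA_i\Big)^{1/2}+C.$$

In both bounds, divide by $\sqrt p$, let $p\to\infty$, and then let $\varepsilon\to0$. ∎

The other standard area of a Finsler surface is the Busemann–Hausdorff area $\mathrm{Area}_{BH}=\int_M\pi|B_x|^{-1}dx$. Comparing it with the widths detects Riemannian metrics.

**Corollary 4.6.** *In the setting of Theorem 4.5,*
$$\frac8\pi\le\lim_{p\to\infty}\frac{\omega_p(M,F)^2}{p\,\mathrm{Area}_{BH}(M,F)}\le\pi.$$
*Equality holds on the right exactly when $F$ is Riemannian. It holds on the left exactly when every unit ball is a parallelogram.*

*Proof.* The Mahler and Blaschke–Santaló inequalities in the plane state that $8\le|B||B^\circ|\le\pi^2$ for symmetric convex bodies. Equality holds exactly for parallelograms and ellipses, respectively [18, Chapter 10]. Apply them at each point, and use Theorem 4.5 and the continuity of $F$. ∎

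The method is two-dimensional, because Lemma 3.3 uses the fact that nonparallel closed curves on a torus intersect. We do not prove that the widths of an arbitrary Finsler surface are sums of lengths of closed geodesics.

## 5. Appendix

*Proof of Proposition 3.1.* Let $\eta>0$ be small, to be fixed below in terms of $\varepsilon$, $\delta$, $d$ and the norms. Subdivide $X$ equivariantly so that $|\Omega_x\triangle\Omega_y|<\eta$ whenever $x$ and $y$ are vertices of a common simplex.

Sets of finite perimeter can be approximated in $L^1$ by polygonal sets with an arbitrarily small increase in length. To see this, mollify, approximate piecewise linearly, and select a level set by the coarea formula. We may therefore assign to the vertices $x$ polygonal colourings $u_x$ with empty blank zone such that
$$u_{-x}=-u_x,\qquad \mathbf M(u_x)\le L+\varepsilon/2,$$
and such that colourings at adjacent vertices differ on a set of area less than $\eta$.

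For a simplex $\sigma$, let $E_\sigma$ be the set where the colourings at its vertices do not all agree. Then $|E_\sigma|\le d\eta$, and $E_\rho\subset E_\sigma$ for every face $\rho$ of $\sigma$.

By induction on $j=\dim\sigma$, we construct finite sets $\mathcal U_\sigma$ and continuous maps $\sigma\to|\mathcal U_\sigma|$. The maps extend those on the faces, and $\mathcal U_\sigma$ contains $\mathcal U_\rho$ for every face $\rho$. Each $u\in\mathcal U_\sigma$ will have the following properties:

1. Its blank zone is covered by $j$ squares of side $\delta$.
2. It has a completion $\bar u$ that agrees with the vertex colourings outside $E_\sigma$.
3. This completion satisfies $\mathbf M(\bar u)\le L+\varepsilon/2+j\varepsilon/(2d)$.

We make the construction for one simplex in each pair $\pm\sigma$, and extend it by oddness. For a vertex $x$, take $\mathcal U_x=\{u_x\}$.

Let $j\ge1$. Let $\mathcal V$ be the union of the sets $\mathcal U_\rho$ over the proper faces $\rho$ of $\sigma$, and fix a completion as above for each member of $\mathcal V$.

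Consider the translates of the square grid of mesh $\delta$. On average, their lines meet $E_\sigma$ in Euclidean length $2|E_\sigma|/\delta$. If $\eta$ is small enough, we can therefore choose a translate whose lines meet $E_\sigma$ in total normed length at most $\varepsilon/(2d)$. We also require that these lines contain no boundary segment of a vertex colouring or of a chosen completion.

List the grid cells in $S$ as $R_1,\dots,R_n$. For each $i$, let $g_i$ be a chosen completion whose length in the interior of $R_i$ is smallest. For $u\in\mathcal V$ and $0\le i\le n$, define
$$u^i=\begin{cases}g_l&\text{on }R_l,\quad l\le i,\\ u&\text{elsewhere.}\end{cases}$$
For $i\ge1$, let $u^{i,*}$ be obtained from $u^i$ by making $R_i$ blank. Let $\mathcal U_\sigma$ consist of all the colourings $u^i$ and $u^{i,*}$.

At most one blank square has been added, so property 1 holds. Both $u^i$ and $u^{i,*}$ have the completion $\bar u^i$, defined by the same formula with $\bar u$ in place of $u$. This completion satisfies property 2.

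In the interior of each cell, the length of $\bar u^i$ is at most that of $\bar u$, by the choice of the $g_l$. Along the grid lines, $\bar u^i$ can jump only within $E_\sigma$, apart from finitely many points. Hence
$$\mathbf M(\bar u^i)\le\mathbf M(\bar u)+\varepsilon/(2d),$$
which gives property 3.

The maps $u\mapsto u^i$ and $u\mapsto u^{i,*}$ preserve the order, and
$$u^{i-1}\preceq u^{i,*}\succeq u^i.$$
Pointwise comparable order-preserving maps induce homotopic maps of order complexes [17, 1.3]. The map $u\mapsto u^0$ is the inclusion, and the map $u\mapsto u^n$ is constant. So the inclusion $|\mathcal V|\to|\mathcal U_\sigma|$ is null-homotopic. The map already defined on $\partial\sigma$ takes values in $|\mathcal V|$, and hence it extends to a map $\sigma\to|\mathcal U_\sigma|$. This completes the induction.

Put $\mathcal U=\bigcup_\sigma\mathcal U_\sigma$. Properties 1 and 3 give (i) and (ii). Since $d\delta^2<1$, no member of $\mathcal U$ is identically zero. The maps on the simplices assemble to an odd continuous map $X\to|\mathcal U|$. ∎
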